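\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\title{Source algebras of blocks with a generalized quaternion\\ or dihedral defect group}
\author{Claude}
\date{Autonomous unpublished manuscript}

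\begin{document}
\maketitle

\begin{abstract}
We show that every block with a generalized quaternion defect group over a $2$-adic ring is Morita equivalent to one of at most six principal blocks by means of a bimodule with endotrivial source, and that all eight endotrivial modules occur. For dihedral defect groups the same holds with trivial source. As a corollary, Puig's finiteness conjecture holds for both families of defect groups. We also obtain derived equivalences with endopermutation sources between any two such blocks with the same defect group and the same number of simple modules.
\end{abstract}

\section{Introduction}

Let $\OO$ be a complete discrete valuation ring of characteristic zero whose residue field $k$ is algebraically closed of characteristic two. Nothing is assumed about its field of fractions. To each dihedral or generalized quaternion $2$-group $P$ we attach the following \emph{standard groups}, which have $P$ as a Sylow subgroup:
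\[
\begin{array}{l|l}
D_4 & D_4,\ \PSL_2(3),\ \PSL_2(5)\\
D_{2^n},\ n\geq3 & D_{2^n};\ \ \PGL_2(q),\ (q^2-1)_2=2^n;\ \ \PSL_2(q),\ (q^2-1)_2=2^{n+1};\ \ A_7\text{ if }n=3\\
Q_{2^n},\ n\geq3 & \text{the double covers with Sylow subgroup $Q_{2^n}$ of the groups listed for }D_{2^{n-1}}
\end{array}
\]
In each family we fix one $q\equiv1$ and one $q\equiv3 \bmod 4$. The principal blocks of these groups are the \emph{standard blocks}. For a given $P$ there are at most six, and their Cartan matrices are pairwise different. Our main results are the following two theorems.

\begin{thm}\label{thm_quat}
Let $B$ and $B'$ be blocks of finite groups $G$ and $G'$ over $\OO$ with defect group $P\cong Q_{2^n}$, $n\geq3$.
\begin{enumerate}
\item $B$ is Morita equivalent to exactly one standard block, by means of a bimodule with vertex $\Delta P$ and endotrivial source. If $Z(P)$ is central in $G$, the source can be taken to be trivial.
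\item For each standard block, each of the eight indecomposable endotrivial $kP$-modules is the reduction of the source of such an equivalence, for a suitable $B$.
\item $B$ and $B'$ are Morita equivalent if and only if $k\otimes B$ and $k\otimes B'$ are, and this happens if and only if their Cartan matrices agree.
\item If $B$ and $B'$ have the same number of simple modules, then they are derived equivalent by means of a complex of bimodules whose indecomposable components have twisted diagonal vertices and endopermutation sources.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm_dih}
Every block over $\OO$ with defect group $D_{2^n}$, $n\geq3$, is splendidly Morita equivalent to exactly one standard block. Parts 3 and 4 of Theorem \ref{thm_quat} also hold for these blocks.
\end{thm}

\begin{corollary}\label{cor_puig}
Puig's finiteness conjecture holds over $k$ and over $\OO$ for all dihedral and generalized quaternion $2$-groups. Up to automorphisms of the defect group there are at most $6$, respectively $48$, source algebras.
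\end{corollary}

Eisele \cite{Ei}, extending \cite{HKL}, proved that two blocks with defect group $Q_{2^n}$ and three simple modules are derived equivalent over a sufficiently large $\OO$, and that they are Morita equivalent over $\OO$ if they are so over $k$. Eaton, Eisele, Kessar, Linckelmann and Schaeffer Fry \cite{EEKLS} recently proved Donovan's conjecture for $Q_{2^n}$. They give a possibly redundant list of Morita classes, and leave open whether each class contains a principal block. They also leave Puig's conjecture open, and name the unknown sources of the Bonnaf\'e--Dat--Rouquier bimodules as the main obstacle. Theorem \ref{thm_quat} settles both questions. For the defect groups considered here, source algebras had been classified for principal blocks by Koshitani and Lassueur \cite{KoLa}, and for dihedral blocks of maximal defect by Koshitani, Lassueur, Tuvay and Y{\i}lmaz \cite{KLTY}. The preprints \cite{OA} announce Donovan's conjecture in general. They concern Morita classes and are not used here.

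We rely on the classification of finite simple groups, on Macgregor's classification of dihedral blocks over $k$ \cite{Mac}, and on the Klein four case due to Craven, Eaton, Kessar and Linckelmann \cite{CEKL}. The proof has four steps.
\begin{enumerate}
\item We glue local equivalences to a stable equivalence between a dihedral block and a standard block, and study the stable self-equivalences of the latter. It turns out that one particular simple module has an endotrivial source, and that Theorem \ref{thm_dih} holds as soon as this source is trivial. This is modelled on Linckelmann's treatment of Klein four defect groups \cite{Li94}.
\item We lift splendid equivalences from dihedral blocks to quaternion blocks with a central involution. Puig \cite{Pu01} has a general theory of such central extensions; we give a direct proof of the case we need.
\item We show that the Bonnaf\'e--Rouquier bimodule has endopermutation sources, which become permutation modules on Klein four subgroups. This uses Rickard's endosplit resolutions \cite{Ri96}, recognized by their Brauer quotients as in \cite{Mi}. Field automorphisms are made algebraic by restriction of scalars, following Digne \cite{Di} and Ruhstorfer \cite{Ru}.
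\item We reduce to quasi-simple groups and their extensions of degree two. The blocks not covered by the third step are handled by duality, an idea taken from \cite{CEKL}.
\end{enumerate}
One would of course like to have such a classification for all tame blocks. We do not obtain it for semidihedral defect groups, where the isolated blocks of exceptional groups seem to need a further argument.

\section{Generalities on dihedral and quaternion blocks}\label{sec_gen}

This section collects the known results we use and proves one Clifford-theoretic lemma. We work over $k$ until Section \ref{sec_final}. An equivalence given by a bimodule is \emph{splendid} if the bimodule has trivial source, and \emph{basic} if it has endopermutation source. We write $l(B)$ for the number of simple $B$-modules. When $|P|\geq8$ we put $Z=Z(P)=\langle z\rangle$. Given a maximal Brauer pair $(P,e_P)$, its subpairs are $(Q,e_Q)$ and its fusion system is $\FF$. General references are \cite{Li} and, for the Dade group, \cite{Th}.

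\begin{enumerate}
\item[(A)] (\cite{Pu99}, \cite[\S9.11]{Li}) If an indecomposable bimodule with endopermutation source $V$ induces a stable equivalence of Morita type, then the defect groups can be identified so that its vertex is $\Delta P$ and the fusion systems agree. Basic Morita equivalences can be composed. Under such an equivalence, $V$ and the source algebra of one block determine the source algebra of the other. The Brauer correspondents in the centralizers of $Z$ are again Morita equivalent, with source the deflation of $V$ to $P/Z$.

\item[(B)] (\cite{CEKL}) A block with Klein four defect group is splendidly Morita equivalent to a standard block. Thus an odd-dimensional source of one of its simple modules is trivial.

\item[(C)] (\cite{Bra,Ol,Er90}) Let $P$ be dihedral or quaternion of order at least $8$. Then $l(B)\leq3$, and $l(B)=1$ if and only if $B$ is nilpotent. Three equal diagonal Cartan invariants occur only for $Q_8$. If $P$ is quaternion, then $\FF/Z$ determines $\FF$. If $P$ is dihedral, let $E_1,E_2$ represent its two classes of Klein four subgroups. They are not $\FF$-conjugate, $\FF$ is determined by the set of $i$ with $\Aut_\FF(E_i)\cong S_3$, and this set has $l(B)-1$ elements. Moreover $C_\FF(z)=\FF_P(P)$ and $N_G(P,e_P)=PC_G(P)$.

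\item[(D)] (\cite[Theorem 2.1]{Mac}) A block $B$ with dihedral defect group of order at least $8$ is Morita equivalent over $k$ to a standard block. We write $S_B$ for the simple module corresponding to the trivial module. It is singled out by its diagonal Cartan invariant.

\item[(E)] (\cite{Bro,BP}) Let $M$ be an indecomposable trivial source $kGb$-$kHc$-bimodule with vertex $\Delta P$, where $P$ is a common defect group. Choose $(P,e_P)$ and $(P,f_P)$ with $e_P\Br_{\Delta P}(M)f_P\neq0$, and put
\[
M_Q=e_Q\Br_{\Delta Q}(M)f_Q,\qquad I_Q=N_{G\times H}(\Delta Q,e_Q\otimes f_Q).
\]
The Brauer pairs of $M$ are the conjugates of the pairs $(\Delta Q,e_Q\otimes f_Q)$. As a module for $I_Q/\Delta Q$, $M_Q$ has no projective summand if $Q<P$. The module $M_P$ is indecomposable projective and determines $M$. The same correspondence holds for all indecomposable trivial source modules. If the two fusion systems agree, then $M$ induces a stable equivalence of Morita type if and only if $M_Q$ induces a Morita equivalence for all fully centralized $Q\neq1$ \cite[\S9.8]{Li}.
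\end{enumerate}

The cokernel of the Cartan matrix of a block has exactly one cyclic factor of order $|P|$, and all others are smaller. The map $X\mapsto\dim X/|G:P|_2$ sends this cokernel onto $\Z/|P|$. Hence a module has height zero if and only if its class has order $|P|$, and stable equivalences of Morita type preserve this property. In particular, if $l(B)\leq2$ in (D), then $S_B$ is the only simple module of height zero. It is then the only one which can have vertex $P$ and an odd-dimensional source \cite{Kn}.

\begin{lemma}[Odd index]\label{lem_odd}
Let $L\leq N$ be normal subgroups of a finite group $NP$, with $|N:L|$ odd and $P$ a $2$-group. Assume that $R=P\cap L$ is dihedral or quaternion of order at least $8$, and that $|P:R|\leq2$. Let $b$ and $b'$ be $P$-stable blocks of $L$ and $N$ such that $b'$ covers $b$ and $P$ is a defect group of $kLPb$. If $R\cong Q_8$, assume that neither $b$ nor $b'$ is nilpotent. Then $kLPb$ and $kNPb'$ are splendidly Morita equivalent.
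\end{lemma}

\begin{proof}
By the Fong--Reynolds theorem we may assume that $b$ is $N$-stable. The kernel $N^0$ of the action of $N$ on the simple $b$-modules has index $1$ or $3$. As $P$ acts on the solvable group $N/L$ through a group of order at most two, there is a $P$-stable subnormal series from $L$ to $N$ which passes through $N^0$ and has factors of prime order. Descending from $b'$, choose at each step a $P$-stable covered block; this is possible because the number of covered blocks is odd. Blocks of subgroups of $N^0$ covering $b$ have at least $l(b)$ simple modules, so for $R\cong Q_8$ none of the chosen blocks is nilpotent.

We may therefore assume that $|N:L|=p$ is prime, and again that $b$ is stable. If $N$ moved a simple $b$-module, it would permute three of them transitively. Then $l(b')=1$ and, by (C), $R\cong Q_8$, which is excluded. So $kNb$ has $p\cdot l(b)$ simple modules. It has $1$ or $p$ blocks, permuted transitively by the linear characters of $N/L$. If it had one, then $l(b)=1$ and $l(b')=3$. But then $R\not\cong Q_8$, so $\Aut(R)$ is a $2$-group and $b'$ is nilpotent by \cite{KP}, a contradiction. Hence there are $p$ blocks. Multiplication by each of them has the same kernel on $kLb$, so this kernel is zero. By dimension $kLb\cong kNb'$, and multiplication by $b'$ is an isomorphism $kLPb\to kNPb'$ of interior $P$-algebras.
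\end{proof}

We call a block \emph{good} if it is Morita equivalent to a standard block by a splendid equivalence in the dihedral case, and by a basic equivalence in the quaternion case. Sections \ref{sec_stable} to \ref{sec_red} show that all blocks are good.

\section{Stable equivalences between dihedral blocks}\label{sec_stable}

In this section $P$ is dihedral of order at least $8$. We assume that all blocks with a smaller non-cyclic dihedral defect group are good, which for $|P|=8$ is (B). The aim is to reduce goodness to a property of the single module $S_B$.

\begin{prop}[Gluing]\label{prop_glue}
Any two blocks $kGb$ and $kHc$ with defect group $P$ and the same number of simple modules are related by a splendid stable equivalence of Morita type.
\end{prop}

\begin{proof}
Identify the defect groups so that the fusion systems agree. For non-cyclic $D\leq P$ the blocks $e_D$ and $f_D$ have one simple module each. So by (E) we have the following uniqueness statement: an indecomposable trivial source module is determined by a maximal Brauer pair $(\Delta D,e_D\otimes f_D)$ whenever the stabilizer of this pair acts on $D$ as a $2$-group. Let $M$ be the bimodule belonging to $(\Delta P,e_P\otimes f_P)$.

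The blocks $e_Z$ and $f_Z$ are nilpotent. Our assumption, applied modulo $Z$, shows that their simple modules have trivial source. Hence both have source algebra $kP$, and there is a splendid Morita bimodule $K$ between them with maximal pair $(\Delta P,e_P\otimes f_P)$. By uniqueness $M_Z=K\oplus K'$, where no summand of $K'$ has vertex $\Delta P$.

Suppose that $K'\neq0$. Since $C_\FF(z)=\FF_P(P)$, it has a maximal Brauer pair of the form $(\Delta Q,e_Q\otimes f_Q)$, and $Z<Q<P$ by (E). Put $J=I_Q\cap(C_G(z)\times C_H(z))$. Then $M_Q=K_Q\oplus K'_Q$ as $J$-modules, where $K'_Q$ is a non-zero projective $J/\Delta Q$-module. By (E) we must have $J\neq I_Q$. So $Q$ is a Klein four group with $\Aut_\FF(Q)\cong S_3$, and $|I_Q:J|=3$.

The module $K_Q$ is a Morita bimodule between $e_Q$ and $f_Q$, and so is indecomposable. Every indecomposable summand of $M_Q$ is non-projective over $I_Q/\Delta Q$ and remains so over $J/\Delta Q$. Therefore $M_Q$ is indecomposable, with maximal pair $(\Delta D,e_D\otimes f_D)$ for $D=N_P(Q)$. By \cite{KP}, the blocks $e_Q$ of $N_G(Q,e_Q)$ and $f_Q$ of $N_H(Q,f_Q)$ both have source algebra $kS_4$, because the Dade group of $D/Q$ and $H^2(S_3,k^\times)$ are trivial. Take the resulting splendid Morita bimodule and form its Brauer quotient at $\Delta Q$. This is an indecomposable $I_Q$-module with the same maximal pair as $M_Q$, and it restricts to a Morita bimodule for the centralizers. By uniqueness it is $M_Q$. Thus $M_Q$ is indecomposable already over $C_G(Q)\times C_H(Q)$, contradicting $K'_Q\neq0$.

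So $M_Z=K$, and $M_Q$ is a Morita bimodule for all $Q\geq Z$. The remaining fully centralized subgroups $Q\neq1$ are generated by an involution $u$ not fused to $z$. Here $e_Q$ and $f_Q$ are nilpotent with defect group $E=\langle u,z\rangle$, so they are splendidly Morita equivalent by (B). By (E) and uniqueness, $M_Q$ is a sum of copies of the Morita bimodule. There is only one copy, since $M_E$ is a Morita bimodule. Now (E) applies.
\end{proof}

Such an equivalence preserves vertices and sources. In the principal block of a standard group $H$, the only trivial source module with vertex $P$ is $k$, since $N_H(P)=PC_H(P)$. So between such blocks the equivalence sends $k$ to $k$.

\begin{lemma}[Stable self-equivalences]\label{lem_self}
Let $C=kHc$ be a standard block, and let $\Phi$ be a stable self-equivalence of Morita type of $C$.
\begin{enumerate}
\item $\Phi(k)$ is an endotrivial $kH$-module.
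\item If $\Phi(k)\cong k$, then there is a splendid stable self-equivalence $\Psi$ such that $\Psi\Phi$ is induced by a Morita equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The module $X=\Phi(k)$ has height zero, so its dimension is odd and $X^*\otimes X=k\oplus Y$. The Tate cohomology of $X^*\otimes X$ is $\widehat{\operatorname{Ext}}{}^*(X,X)\cong\widehat H^*(H,k)$. Hence $Y$ has no Tate cohomology. Centralizers of involutions in $H$ are $2$-nilpotent, and for such groups every non-projective module in the principal block has non-zero cohomology \cite{Be}. So $cY$ is projective.

Put $Y'=(1-c)Y$. Let $Q\neq1$ be an elementary abelian $2$-subgroup and $O=O_{2'}(C_H(Q))$. Then $\Br_Q(c)$ is the projection onto the $O$-fixed points. Call a $kQ$-module small if it is projective relative to the proper subgroups of $Q$. By Nagao's theorem, the complement of $X^O$ in $X$ is small, and so is $(Y')^O$. The first fact shows that the complement of the $O$-fixed points in $X^*\otimes X$ is small. Hence $Y'$ is small. By induction $Y'$ is free over every such $Q$, and so it is projective by Chouinard's theorem.

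2. We use the structure of the projective modules and of the Auslander--Reiten quiver given in \cite{Er77,Er90}. There are $l(C)-1$ tubes of rank three, and $\Phi$ permutes the modules at their mouths. A simple module $T\not\cong k$ with uniserial projective cover lies at such a mouth, together with $\Omega T$, which has top $k$, and $\Omega^{-1}T$, which has socle $k$. Since $k$ occurs neither in the top nor in the socle of $\Phi(T)$, we get $\Phi(T)\cong T$ if $\Phi$ stabilizes this tube.

Next, $\Phi$ preserves the almost split sequence ending in $\Omega^{-1}k$, so it permutes the summands of the heart $\rad P(k)/\soc P(k)$. If it fixes a non-projective uniserial module $U$ and the top of $U$, then it fixes $\rad U$, because the stable homomorphisms from $U$ to its top form a one-dimensional space. Now we go through the cases $H\neq P$.
\begin{itemize}
\item For $q\equiv1\bmod4$, each of the tubes contains a simple module $T$ as above. So $\Phi$ permutes the simple modules.
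\item For $\PSL_2(q)$ with $q\equiv3\bmod4$, the heart is the sum of the two non-trivial simple modules.
\item For $\PGL_2(q)$ with $q\equiv3\bmod4$, the heart is the sum of uniserial modules $(k,T)$ and $(T,k)$. The one with top $k$ is fixed, hence so is $T$.
\item For $A_7$, the heart is the sum of uniserial modules $(14,k,20)$ and $(20,k,14)$, and $P(20)$ is uniserial. The diagonal automorphism of $\PSL_2(9)$ swaps the two tubes of its principal block. Proposition \ref{prop_glue} transports it to a splendid $\Psi$ which fixes $k$ and swaps the two tubes of $C$. Composing with $\Psi$ if necessary, $\Phi$ fixes $20$, and then in turn $(20,k,14)$, $(k,14)$ and $14$.
\end{itemize}
A stable equivalence of Morita type which permutes the simple modules is induced by a Morita equivalence \cite[\S4.14]{Li}.
\end{proof}

\begin{prop}\label{prop_crit}
Let $B$ be a block with defect group $P$. Then $S_B$ has vertex $P$ and an endotrivial source $V$, and the following are equivalent: $B$ is good; $V$ is trivial; $S_B$ restricts to a permutation module on each Klein four subgroup of $P$.
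\end{prop}

\begin{proof}
Let $\Theta$ be a Morita equivalence from a standard block $C$ to $B$. Let $M$ be a splendid stable equivalence from $C$ to $B$, and put $\Phi=M^{-1}\Theta$. Then $S_B$ corresponds under $M$ to the endotrivial module $\Phi(k)$, which gives the first claim. If $V$ is trivial, then $\Phi(k)\cong k$. By Lemma \ref{lem_self}, $M\Psi^{-1}$ is then induced by a Morita equivalence, which is splendid. The converse is clear. Finally, for a Klein four subgroup $E$ we have $V|_E\cong\Omega^{a(E)}k\oplus\text{free}$ with $a(E)\in\Z$. By \cite{CT}, $V$ is trivial if and only if $a(E_1)=a(E_2)=0$.
\end{proof}

\begin{lemma}[Restriction]\label{lem_res}
Let $N\trianglelefteq G$, and let $B$ be a block of $G$ covering a block $b$ of $N$. Assume that $P$ is a defect group of the Fong--Reynolds correspondent of $B$, and that $1\neq P\cap N\neq P$. Then $B$ is good if and only if the block $B'=kNPb$ is good.
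\end{lemma}

\begin{proof}
We may assume that $b$ is $G$-stable. The block $B'$ has defect group $P$. Its involutions are not all fused, so $l(B')\leq2$. Choose a simple constituent $S_0$ of $S_B|_N$ such that the Clifford correspondent of $S_B$ has vertex $P$. Its restriction to $NP$ is $\widehat S_0\otimes W$, where $\widehat S_0$ extends $S_0$ and $W$ is a module for $NP/N$. A source $V$ of $S_B$ is a summand of $(\widehat S_0\otimes W)|_P$. As $\dim V$ is odd, $\widehat S_0|_P$ has an odd-dimensional summand \cite{BC}. So $\widehat S_0$ has vertex $P$ and an odd-dimensional source, that is, $\widehat S_0=S_{B'}$.

Since $z\in N$, a Klein four group $E\leq P$ acts on $W$ through a group of order at most two. Thus $W|_E$ is a permutation module. If $B'$ is good, then $V|_E$ is therefore a permutation module and $B$ is good. If $B$ is good, then $k$ is a summand of $V'\otimes W$ for some source $V'$ of $S_{B'}$. On restriction to $E$ this forces $V'|_E\cong k\oplus\text{free}$. So $B'$ is good.
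\end{proof}

\begin{lemma}[Duality]\label{lem_dual}
Let $B$ be a block of $G$ with defect group $P$. Assume that, for some $m\geq0$, it is stable under $\alpha\colon\sum\lambda_gg\mapsto\sum\lambda_g^{2^m}g^{-1}$. Then $B$ is good in each of the following cases:
\begin{enumerate}
\item[(a)] $E_1$ and $E_2$ are not conjugate in $G$;
\item[(b)] $l(B)=2$;
\item[(c)] $|P|=8$, $l(B)=3$, and $\alpha$ fixes a simple module with uniserial projective cover;
\item[(d)] $G$ has index two in a group in which $B$ is covered by a block with a dihedral or semidihedral defect group of order $2|P|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Green correspondent of $S_B$ in $N_G(P)$ is induced from a module for $PC_G(P)$ in the block $e_P$. The restriction of that module to $P$ is a multiple of a single source $V$, so $V$ is determined by $(P,e_P)$. Define $a(E)$ using this $V$. There is $g\in N_G(P)$ with $\alpha(e_P)={}^ge_P$. Since $\alpha$ fixes $S_B$ and sends $\Omega^ak$ to $\Omega^{-a}k$, we get $a({}^gE)=-a(E)$. It suffices to show either that $g$ preserves the $P$-classes of $E_1$ and $E_2$, or that $a(E_1)=a(E_2)$.

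Case (a) is clear. In case (b), $g$ preserves $\FF$, and only one of the groups $\Aut_\FF(E_i)$ is $S_3$.

In case (c), the given simple module $T$ lies at the mouth of a tube of rank three. By Proposition \ref{prop_glue} it corresponds to a Heller translate of a $4$-dimensional simple $k\PSL_2(9)$-module, so its vertex $E$ is a Klein four group \cite{Er77}. The Green correspondent of $T$ determines a $G$-class of Brauer pairs $(E,e)$, which $\alpha$ must fix. As $E_1$ and $E_2$ are not $\FF$-conjugate, $g$ preserves their classes.

In case (d) we may choose the larger defect group so that it contains $P$ and fixes $e_P$. It swaps the classes of $E_1$ and $E_2$ and fixes $S_B$. Hence $a(E_1)=a(E_2)$.
\end{proof}

\section{Lifting along the central involution}

Here $P$ is quaternion and $Z$ is central in the groups $G$ and $H$. A bar denotes passage to the quotient by $Z$; for a module, $\bar M=M/(z-1)M$.

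\begin{prop}\label{prop_lift}
Let $B$ and $C$ be blocks of $G$ and $H$ with defect group $P$. Let $M_0$ be an indecomposable trivial source $\bar B$-$\bar C$-bimodule with vertex $\Delta\bar P$ which induces a stable equivalence of Morita type. Then $M_0\cong\bar M$ for a trivial source $B$-$C$-bimodule $M$ with vertex $\Delta P$. If $M_0$ induces a Morita equivalence, then so does $M$.
\end{prop}

\begin{proof}
Choose an indecomposable summand $M$ of $\Ind_{\Delta P}^{G\times H}k$ such that $M_0$ is a summand of $\bar M$. It has vertex $\Delta P$. We have to show that $\bar M$ is indecomposable.

For $Z\leq Q\leq P$ put $\tilde Q=(Z\times Z)\Delta Q$ and $N_Q=N_{G\times H}(\tilde Q)$. The group $\tilde Q$ permutes a basis of $M$, with $Z\times1$ acting freely. Therefore
\[
\Br_{\Delta\bar Q}(\bar M)\cong\bigoplus_D\overline{\Br_D(M)},
\]
where $D$ runs through the complements of $Z\times1$ in $\tilde Q$ which contain $\Delta Z$. By (E), this $N_Q$-module is a direct sum of conjugates of modules of the form $\Ind_{I_{Q'}}^{N_{Q'}}\overline{M_{Q'}}$ with $|Q'|=|Q|$. For $Q=P$ there is only one summand. In particular all Brauer pairs of $\bar M$ at $\Delta\bar P$ are conjugate, and so they are Brauer pairs of $M_0$. By (A) and (C), $(P,e_P)$ and $(P,f_P)$ have the same fusion system.

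Let $I$ be the stabilizer of $e_Q\otimes f_Q$ in $N_Q$. Induction from $I$ to $N_Q$ is a Morita equivalence on the modules lying over $e_Q\otimes f_Q$. We claim that the simple $I$-modules over $e_Q\otimes f_Q$ restrict to pairwise non-isomorphic simple $I_Q$-modules. For $Q=Z$ we have $I=I_Q$, so let $Q>Z$. Then $e_Q$ and $f_Q$ have cyclic defect groups, and $I_0=C_G(Q)\times C_H(Q)$ has a unique simple module in $e_Q\otimes f_Q$. The group $I/I_0$ consists of the pairs of elements of $\Aut_\FF(Q)$ which agree on $\bar Q$. The pairs with second entry $1$ form a normal $2$-subgroup $I_1/I_0$, and $I=I_1I_Q$. The unique simple $I_1$-module over $e_Q\otimes f_Q$ restricts to that of $I_0$. So $kI_1$ and $kI_0$ have the same image in the endomorphism ring of any semisimple $I$-module over $e_Q\otimes f_Q$. Then so do $kI$ and $kI_Q$, which proves the claim.

Put $W=\overline{M_Q}$, and regard all modules below as modules for the quotients by $\tilde Q$. Let $Q<P$. Then $W$ has no projective summand. Indeed, $M_Q$ is free over $kZ$, so such a summand would lift to a projective summand of $M_Q$ over $I_Q/\Delta Q$. Hence $W$ lies in the radical of its injective hull $U$. By the claim and Frobenius reciprocity, every homomorphism from $\Ind_{I_Q}^IU$ to a simple module kills $\Ind_{I_Q}^IW$. So the latter has no projective summand either. Consequently no summand of $\bar M$ has a vertex smaller than $\Delta\bar P$. For $Q=P$, the module $W$ is indecomposable projective, and by the claim $\Ind_{I_P}^IW$ has a simple top. Hence $\bar M$ is indecomposable.

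Finally, $M$ is projective on both sides. If $M_0$ induces a Morita equivalence, then $C^{\mathrm{op}}\to\End_B(M)$ is a map of free $kZ$-modules which is bijective modulo $z-1$. So it is bijective, and $M$ is a progenerator because $\bar M$ is.
\end{proof}

Every automorphism of $\bar P$ lifts to $P$, so any identification of the dihedral defect groups lifts to the quaternion ones. We obtain:

\begin{corollary}\label{cor_central}
If $Z$ is central in $G$ and $\bar B$ is good, then $B$ is splendidly Morita equivalent to a standard block.
\end{corollary}

\section{The source of the Bonnaf\'e--Rouquier bimodule}

Let $\widehat\bG$ be a reductive group in odd characteristic whose identity component $\bG$ has index at most two. Let $F$ be an endomorphism some power of which is a Frobenius map. Put $G_1=O^2(\bG^F)$, and let $\Gamma\leq\widehat\bG^F$ satisfy $\Gamma\cap\bG=G_1$ and $\Gamma\bG=\widehat\bG$.

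Let $t\in\bG^{*F}$ be semisimple of odd order, and let $\bM$ be an $F$-stable Levi subgroup of $\bG$ whose dual contains $C_{\bG^*}(t)$. Write $e\in k\bG^F$ and $f\in k\bM^F$ for the Brou\'e--Michel idempotents of $t$. They are supported on elements of odd order, so they lie in $kG_1$ and $kM_1$, where $M_1=\bM\cap G_1$.

\begin{prop}\label{prop_br}
Let $N\leq\Gamma$ satisfy $N\cap G_1=M_1$ and $NG_1=\Gamma$. Assume that $N$ normalizes $\bM$, $f$ and a parabolic subgroup $\bM\bU$. Then $k\Gamma e$ and $kNf$ are Morita equivalent by means of a bimodule whose indecomposable summands have endopermutation sources. These sources restrict to permutation modules on all Klein four subgroups of their vertices.
\end{prop}

\begin{proof}
Let $Y=\{x\bU\mid x^{-1}F(x)\in\bU F(\bU)\}\subseteq\bG/\bU$, a smooth variety of pure dimension $d$. By \cite{BR}, $H_c^*(Y,k)f$ is concentrated in degree $d$ and induces a Morita equivalence between $k\bG^Fe$ and $k\bM^Ff$.

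Let $Y_0$ be the image in $Y$ of the corresponding variety for the simply connected cover of $[\bG,\bG]$, and put $Y_1=G_1Y_0$. By Lang's theorem $Y$ is the disjoint union of the $gY_1$ for $g\in\bG^F/G_1$. The group $\Lambda=(G_1\times M_1)\Delta N$ acts on $Y_1$ by $(g,m)x\bU=gxm^{-1}\bU$. Put $X=H^d_c(Y_1,k)f$. The equivalence above is graded by $\bG^F/G_1\cong\bM^F/M_1$, with identity component $X$. So $X$ induces a Morita equivalence between $kG_1e$ and $kM_1f$, and $\Ind_\Lambda^{\Gamma\times N}X$ induces one between $k\Gamma e$ and $kNf$ \cite{Mar}. It suffices to prove that $X|_Q$ is an endopermutation module for each $2$-subgroup $Q\leq\Lambda$, and a permutation module if $Q$ is a Klein four group.

By \cite{Ri94} there is a bounded complex $\mathcal C$ of trivial source $k\Lambda$-modules such that $\Br_Q(\mathcal C)$ computes $H_c^*(Y_1^Q,k)\Br_Q(f)$ for every $2$-subgroup $Q$. We use two facts from \cite{BDR}, both proved there for disconnected groups.
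\begin{itemize}
\item If $Y^Q\neq\emptyset$, then $Q$ is conjugate under $\bG^F\times1$ to some $\Delta Q_0$ with $Q_0\leq N$. The variety $Y^{\Delta Q_0}$ is the Deligne--Lusztig variety of $C_\bG(Q_0)$ attached to $C_\bU(Q_0)$ (\S3.A). In particular it has a pure dimension $d(Q)$.
\item $\Br_{Q_0}(f)$ is a sum of idempotents of series which are regular for the pair $C^\circ_\bM(Q_0)\leq C^\circ_\bG(Q_0)$, that is, whose connected dual centralizers lie in the dual Levi subgroup (\S4.C). Their part of the cohomology is concentrated in degree $d(Q)$.
\end{itemize}
So $\Br_Q(\mathcal C)$ has cohomology only in degree $d(Q)$, and it is acyclic if $Y_1^Q=\emptyset$.

Recall that a bounded complex of trivial source modules, all of whose Brauer quotients have cohomology only in degree zero, is homotopy equivalent to a trivial source module in degree zero (\cite{Bou}, \cite[Appendix]{BDR}). Applied to $\mathcal C\otimes\mathcal C^*$, this shows that $X\otimes X^*$ is a trivial source module. The first assertion follows.

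Let $E\leq\Lambda$ be a Klein four group with subgroups $C_1,C_2,C_3$ of order two. If $Y_1^E=\emptyset$, then $\Br_E(X\otimes X^*)=0$. So $X|_E$, a summand of $X\otimes X^*\otimes X$, is projective relative to the $C_i$, and is therefore a permutation module. Otherwise, decomposing the tangent space at a fixed point into eigenspaces for $E$ gives
\begin{equation}\label{eq_borel}
d(1)-d(E)=\sum_{i=1}^3\bigl(d(C_i)-d(E)\bigr).
\end{equation}
Let $\mathcal D_i$ be the augmentation $k[E/C_i]\to k$, placed in degrees $-1$ and $0$. Its Brauer quotient at $Q\leq E$ has cohomology $k$, in degree $-1$ if $Q\leq C_i$ and in degree $0$ otherwise. By \eqref{eq_borel}, all Brauer quotients of
\[
\mathcal C[d(E)]\otimes\bigotimes_{i=1}^3\mathcal D_i^{\otimes(d(C_i)-d(E))}
\]
have cohomology only in degree zero. The cohomology of this complex is $X|_E$, which is therefore a permutation module.
\end{proof}

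\begin{corollary}\label{cor_br}
In Proposition \ref{prop_br}, let $B_1$ be a block of $k\Gamma e$ with a dihedral or quaternion defect group $P$. In the dihedral case keep the assumption of Section \ref{sec_stable}. Then the corresponding block $B_2$ of $N$ has defect group isomorphic to $P$, and if $B_2$ is good, so is $B_1$.
\end{corollary}

\begin{proof}
By (A), only the dihedral case needs an argument. Let $W$ be a source of the bimodule. Then $S_{B_1}$ is a summand of $\Ind_P^\Gamma(W\otimes S_{B_2}|_P)$. By the Mackey formula its restriction to any Klein four group is a permutation module. Now apply Proposition \ref{prop_crit}.
\end{proof}

\section{Reduction to quasi-simple groups}\label{sec_red}

\begin{thm}\label{thm_good}
Every block with a dihedral or quaternion defect group of order at least $8$ is good.
\end{thm}

We treat the dihedral groups first, by increasing order, and then the quaternion groups. So Section \ref{sec_stable} is available in the dihedral case, and Corollary \ref{cor_central} in the quaternion case. Let $\mu(G)$ be the product of the orders of the non-abelian composition factors of $G$. It does not increase on passing to subgroups, quotients or central extensions. For the rest of this section, $B$ is a block of $G$ with defect group $P$ which is not good, chosen with $(\mu(G),|G:Z(G)|,|G|)$ lexicographically minimal.

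\begin{prop}\label{prop_red}
We have $G=LP$, where $L$ is a quasi-simple normal subgroup of index at most two, and $Z(L)=Z(G)=C_G(L)$ has odd order. The block $B$ covers a stable block $b$ of $L$ with defect group $R=P\cap L$. If $P$ is quaternion, then $b$ is not nilpotent, and so $R$ is quaternion.
\end{prop}

\begin{proof}
By the Fong--Reynolds theorem, every block of a normal subgroup covered by $B$ is $G$-stable. Suppose that $O_2(G)\neq1$, so that $z\in O_2(G)$. In the quaternion case $z$ is then central and Corollary \ref{cor_central} applies. In the dihedral case $z$ acts trivially on the endotrivial source of $S_B$, which must then be trivial. Hence $O_2(G)=1$.

Let $N\geq Z(G)$ be normal with $N\cap P=1$. By Fong's second reduction, $B$ is Morita equivalent to a block $B'$ of an odd central extension of $G/N$ with defect group $P$. The equivalence is basic, and is given by tensoring with an extension $W$ of a simple $kN$-module of defect zero. If $N\neq Z(G)$, then $B'$ is good. This makes $B$ good in the quaternion case. In the dihedral case, for each Klein four group $E\leq P$, the module $W|_{NE}$ is the simple module of a nilpotent block with defect group $E$. It has trivial source by (B). So $S_B=W\otimes S_{B'}$ is a permutation module over $E$, and again $B$ is good. Thus every normal subgroup meeting $P$ trivially is central.

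In the quaternion case, suppose that $B$ covers a nilpotent block of a normal subgroup $N$ with $N\cap P\neq1$. By \cite{KP} it is basic Morita equivalent to a block of a group in which $N\cap P$ is normal, and so it is good. Hence this does not occur.

It follows that $F^*(G)=Z(G)L$, where $L\neq1$ is the layer of $G$. The group $R=P\cap L$ is the direct product of its intersections with the components, and each of these is non-trivial. So either $L$ is quasi-simple, or $P\cong D_8$ interchanges two components with blocks of defect one.

Let $P$ be dihedral and $R\neq P$. By Lemma \ref{lem_res}, $G=LP$. If there are two components, then $S_B$ is tensor induced from a trivial source module, and $P\cong C_2\wr C_2$ permutes a basis of it. So $L$ is quasi-simple. If $R$ is not cyclic, then $|P:R|=2$. If $R$ is cyclic, then $b$ is nilpotent and $S_B|_L$ is simple. Choose $E$ such that $S_B|_E$ is not a permutation module. Then $S_B|_{LE}$ is the simple module of a nilpotent block with dihedral defect group $RE$, and it does not have trivial source. By induction $RE=P$, so again $|P:R|=2$.

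In the other cases $R$ is dihedral or quaternion of order at least $8$, and $|P:R|\leq2$. By Schreier's conjecture $G/L$ is solvable, so the stability of all covered blocks implies that $PL/L$ is a Sylow $2$-subgroup of it (see \cite[\S2.1]{EEKLS}). Hence $G/L$ has a normal $2$-complement $N/L$. Lemma \ref{lem_odd} and minimality give $G=LP$.
\end{proof}

\begin{prop}\label{prop_lie}
$L$ is not a quotient of a group $K=\bH^F$ with $\bH$ simple and simply connected in odd characteristic.
\end{prop}

\begin{proof}
Assume that it is. The Ree groups do not occur, since their automorphism groups have abelian Sylow $2$-subgroups. Of the minimality of $G$ we use only that of $\mu(G)$.

\emph{Step 1: an algebraic group containing $G$.} If $G\neq L$, choose $s\in P\setminus L$ with $s^2\in Z$. It induces an automorphism $\sigma$ of $K$. Modulo inner-diagonal automorphisms, $\sigma$ has order at most two. By \cite[Theorem 2.5.1]{GLS} it is therefore, up to an inner-diagonal automorphism, induced either by an algebraic automorphism commuting with $F$, or by an endomorphism $F_0$ with $F_0^2=F$. In the second case we replace $\bH$ by $\bH\times\bH$ and $F$ by $(x,y)\mapsto(F_0y,F_0x)$. This does not change $K$, and $F_0$ is now induced by the swap. So in both cases $\sigma$ is an algebraic automorphism of $2$-power order commuting with $F$.

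Choose an $F$-stable, $\sigma$-stable maximal torus $\bT$ contained in a $\sigma$-stable Borel subgroup. The central product $\bH'=(\bH\times\bT)/Z(\bH)$ has connected centre, and $F$ and $\sigma$ act on it. Let $y\in K$ be a $2$-element lifting $s^2$. Then $\sigma^2$ acts on $\bH$ as conjugation by $y$. Hence $y\in\bT$, and the same is true on $\bH'$. Let $\hat s$ generate a copy of $\langle s\rangle$ acting through $\sigma$, and put
\[
\widehat\bG=(\bH'\rtimes\langle\hat s\rangle)\big/\langle O_2(Z(K)),\,y^{-1}\hat s^2\rangle .
\]
Its identity component $\bG=\bH'/O_2(Z(K))$ has index two and connected centre. The image of $K\langle\hat s\rangle$ maps onto $G$ with kernel of odd order. After inflating $B$ we may assume that it is $G$. If $G=L$ we take $\sigma=1$ and $\widehat\bG=\bG$.

With $G_1=O^2(\bG^F)$ and $\Gamma=G_1G$, the group $G_1/L$ is abelian of odd order. An odd number of blocks of $G_1$ cover $b$, so one of them, $b_1$, is $P$-stable. Let $t$ be its semisimple label, and let $\bM$ be dual to the smallest Levi subgroup $\bM^*$ containing the connected group $C_{\bG^*}(t)$. The $\bG^F$-class of the pair $(\bM,f)$ is $P$-stable, and the stabilizer of this pair in $\bG^F$ is $\bM^F$. As $\bG^F=G_1\bM^F$, its stabilizer $N$ in $\Gamma$ satisfies $N\cap G_1=M_1$ and $NG_1=\Gamma$.

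\emph{Step 2: if $\bM\neq\bG$, then $N$ normalizes a parabolic subgroup with Levi complement $\bM$.} We may assume that $G\neq L$. Let $s'\in N\setminus M_1$.

Suppose first that all simple factors of $\bM$ are classical. Since $t$ has odd order and is isolated in $\bM^*$, it is central there. The fundamental group of $[\bG,\bG]$ is a $2$-group, so $t$ lies in the torus $Z^\circ(\bM^*)$. The cocharacter lattice of this torus is $A=\Hom(\bM,\mathbb G_m)$, on which $s'$ acts with order at most two. As $s'$ fixes $f$, it fixes $t$ and also its square root $t_1$ of odd order. So $t=t_1\cdot s'(t_1)$ lies in the subtorus with cocharacter lattice $A^{s'}$. No coroot outside $\bM$ vanishes on $t$, so none vanishes on $A^{s'}$. A generic element of $A^{s'}$ now defines the required parabolic subgroup.

Otherwise the type is $E_7$ or $E_8$, so $\sigma$ is inner or swaps two simple factors. If it is inner, then $s'$ acts as an element of $\bG^F$ stabilizing $(\bM,f)$, that is, as an element of $\bM^F$. Any parabolic subgroup will do. If it swaps the factors, choose a parabolic subgroup in the first and take its $s'$-conjugate in the second. This is stable because $s'^2\in\bM$.

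\emph{Step 3: $\bM=\bG$.} Suppose not. Then $\mu(N)<\mu(G)$, so $B_1=k\Gamma b_1$ will be good by Corollary \ref{cor_br} once we know that it has defect group $P$. The Fong--Reynolds correspondent of $B_1$ over $b$ has a defect group of order $|P|$ which meets $L$ in a defect group of $b$. Since $G/L$ is a Sylow $2$-subgroup of $\Gamma/L$, this defect group is conjugate into $G$, and then to $P$. So $B_1$ is good.

If $P$ is dihedral and $R\neq P$, Lemma \ref{lem_res} shows that $B$ is good. In the other cases Lemma \ref{lem_odd} does so, unless $R\cong Q_8$ and $b_1$ is nilpotent. In that case $G_1$ induces outer diagonal automorphisms of odd order on $L$, so the type is $A$ or $E_6$ and all factors of $\bM$ are classical. Unipotent $2$-blocks of such groups are principal (\cite[Theorem 21.14]{CE}, \cite{En}). Thus $b_1$ is Morita equivalent to the principal block of $M_1$, and $M_1$ is $2$-nilpotent. This forces $\bM$ to be a torus, since otherwise $M_1$ has a section $A_4$. But then $kQ_8$ would be Morita equivalent to a commutative algebra. So $B$ is good in all cases, a contradiction.

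\emph{Step 4: isolated blocks.} Now $t$ is isolated in $\bG^*$. In the classical types it is central, so $b$ is principal and $P$ is a Sylow subgroup of $G$. The quaternion case contradicts the Brauer--Suzuki theorem. In the dihedral case Lemma \ref{lem_dual}(a) applies.

The isolated $2$-blocks of the exceptional types, with their defect groups, are determined in \cite{En} and \cite{KM}; see also \cite[Lemma 5.2]{EKKS} and \cite[\S5]{Mac}. With two exceptions, the defect groups in $L$ are trivial or contain $C_2^3$, $C_4\times C_4$ or a semidihedral group, and none of this is possible for $R$. The exceptions are the unipotent blocks of $E_7(q)$ labelled by $E_6[\theta]$ and $E_6[\theta^2]$, where $\theta$ is a primitive cube root of unity. Their defect groups are dihedral of order $(q^2-1)_2$ in the adjoint group, and dihedral of half that order in $L$. Their unipotent characters have field of values $\mathbb Q(\theta)$ \cite{Ge}. Duality and the Frobenius map of $k$ therefore both interchange the two blocks, and $B$ is stable under $\alpha$ with $m=1$. If $G=L$, Lemma \ref{lem_dual}(d) applies. If $G\neq L$, then exactly one of $E_1,E_2$ lies in $L$, and Lemma \ref{lem_dual}(a) applies.
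\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_good}]
We go through the remaining possibilities for $L$. By minimality the central character of $b$ is faithful.

Let $L=A_m$ with $m\neq6$. The defect groups in $S_m$ and $A_m$ are Sylow subgroups of $S_{2w}$ and $A_{2w}$. So $P\cong D_8$, with $w=2$ and $G=S_m$, or $w=3$ and $G=A_m$. The block is real, and $E_1$, $E_2$ have different orbit structures. Lemma \ref{lem_dual}(a) applies.

Let $L$ be of Lie type in characteristic two (including the Tits group), or an exceptional odd cover of $A_6$, $U_4(3)$ or $G_2(3)$. Here every block of positive defect has maximal defect and is determined by its central character. By the theorems of Burnside, Brauer--Suzuki and Gorenstein--Walter, the only case not already treated is $L=3.A_6$ with $P$ dihedral. Then $B$ is stable under $\alpha$ with $m=1$, and Lemma \ref{lem_dual}(a) applies.

There remain the sporadic groups, their triple covers, $3.A_7$ and $3.\Omega_7(3)$. Outer automorphisms invert the centres of these triple covers, so $G=L$ unless $L$ is simple. The $2$-blocks of these groups are known (\cite{La}, \cite[\S5]{Mac}, \cite{CTbl}), and we use the following facts about the faithful ones.
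\begin{itemize}
\item None has a quaternion defect group. If $L$ is simple, none has a cyclic defect group of order greater than two.
\item There is at most one block with a given central character and a given non-cyclic dihedral defect group.
\item A non-abelian dihedral defect group has order $8$. Such a block has two simple modules unless $L$ is $He$, $Suz$, $Co_1$, $Fi_{24}'$ or $O'N$. In the first four cases it has three simple modules of different dimensions, and one of these has a uniserial projective cover. For $O'N$ it is covered by a block of $O'N.2$ whose defect group has order $16$ and maximal class.
\end{itemize}
By the first two facts, $P$ is dihedral, $R$ is not cyclic, and $B$ is stable under $\alpha$ with $m=1$. If $G\neq L$, Lemma \ref{lem_dual}(a) applies. If $G=L$, one of (b), (c), (d) applies by the third fact. So there is no counterexample.
\end{proof}

\section{Transfer to $\OO$ and derived equivalences}\label{sec_final}

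We need two more ingredients. The first shows that the endotrivial sources in Theorem \ref{thm_quat} cannot be avoided.

\begin{prop}\label{prop_realize}
Let $H$ be a standard group for $P=Q_{2^n}$, and let $V$ be an indecomposable endotrivial $kP$-module. Then some block is Morita equivalent to the principal block of $H$ by means of a bimodule with source $V$.
\end{prop}

\begin{proof}
The group $H$ has an irreducible character $\chi$ of degree $2m$, with $m$ odd and $\chi(z)=-\chi(1)$, whose values lie in $\mathbb Q(\zeta+\zeta^{-1})$ for a primitive $2^{n-1}$-th root of unity $\zeta$. Its degree is $2$ for $P$ and $14$ for $2.A_7$. In the other cases it has degree $q\pm1$ and belongs to a character of order $2^{n-1}$ of a maximal torus. On a subgroup $Q_8$ it is an odd multiple of the faithful irreducible character, so $\chi$ is symplectic.

Let $r\nmid|H|$ be a prime congruent to $-1$ or to $2^{n-1}+1$ modulo $2^n$. Then $\chi$ is realized on a symplectic space over $\mathbb F_r$, so $H$ acts on the extraspecial group of order $r^{1+2m}$ and exponent $r$. The Weil representation $W_r$ of the semidirect product over $k$ has dimension $r^m\equiv r\bmod2^n$. The involution $z$ permutes a basis of $W_r$ with exactly one fixed point, so $W_r|_P$ is endotrivial.

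The group of endotrivial $kP$-modules is $\Z/4\oplus\Z/2$ \cite{CT}. Taking dimensions modulo $2^n$ maps two modules $W_r$, one for each congruence class, to generators of a non-cyclic group of order four. Hence these two modules generate. So $V$ is the non-projective part of a tensor product $W$ of such modules. Let $N$ be the direct product of the corresponding extraspecial groups. Then $W\otimes-$ is the required equivalence with a block of $N\rtimes H$.
\end{proof}

\begin{prop}\label{prop_derived}
Two standard blocks over $\OO$ with the same defect group and the same number of simple modules are derived equivalent by means of a complex as in Theorem \ref{thm_quat}(4).
\end{prop}

\begin{proof}
First let $C$ and $C'$ be dihedral standard blocks over $k$, of groups $H$ and $H'$, with $|P|\geq8$. They are derived equivalent \cite{Ho}. By \cite{Ri91} we may take a bounded tilting complex $X$ of $C'$-$C$-bimodules whose terms are projective except for $X^0$, and $X^0$ induces a stable equivalence of Morita type. Let $M$ be the bimodule of Proposition \ref{prop_glue}. By Lemma \ref{lem_self}(1), $X^0$ sends $k$ to an endotrivial module $U$. So does the stable equivalence given by the principal block component of $U\otimes_kM$. By Lemma \ref{lem_self}(2) we can compose $M$ with a splendid stable self-equivalence, and $X$ with a Morita self-equivalence, so that $X^0$ is this component plus a projective bimodule. For $P=D_4$, the complex of \cite{Ri96} has this form with $U=k$.

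Now put $\mathcal R=\OO$ in the dihedral case. In the quaternion case put $\mathcal R=\OO Z$, apply the above to the dihedral quotients, and consider bimodules on which $\Delta Z$ acts trivially. In both cases $\mathcal R$ is complete and local with residue field $k$. The module $U$ lifts to an endotrivial lattice \cite{LMS}. The bimodule $M$ lifts to an $\mathcal R$-free trivial source bimodule, by Proposition \ref{prop_lift} in the quaternion case. Projective bimodules lift as well. So each $X^i$ lifts to an $\mathcal R$-free bimodule $\widehat X^i$ with vertices and sources of the required kind. For $i\neq j$ one of $\widehat X^i$, $\widehat X^j$ is projective over a symmetric $\mathcal R$-algebra. Hence $\Hom(\widehat X^i,\widehat X^j)$ is $\mathcal R$-free and reduces to $\Hom(X^i,X^j)$.

The complexes $X^*\otimes_{C'}X$ and $X\otimes_CX^*$ have projective terms outside degree zero and cohomology only in degree zero. They are therefore homotopy equivalent to $C$ and $C'$. It follows that every chain map $X\to X[2]$ is null-homotopic. The obstructions to lifting the differential from one power of the maximal ideal of $\mathcal R$ to the next are such chain maps, so the differential lifts to $\widehat X$. The natural maps from the two blocks to the one-sided endomorphism complexes of $\widehat X$ are maps of bounded complexes of free $\mathcal R$-modules. They become quasi-isomorphisms over $k$, so they are quasi-isomorphisms, and $\widehat X$ is a tilting complex.
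\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_quat} and \ref{thm_dih} and of Corollary \ref{cor_puig}]
By Theorem \ref{thm_good}, $k\otimes B$ is good. Let $P$ be quaternion, and let $V$ be the source of a basic equivalence with a standard block $C$. By (A), the Brauer correspondent of $k\otimes B$ in $C_G(z)$ is Morita equivalent to $C$, with source the deflation $V_Z$ of $V$ to $P/Z$. Its simple module corresponding to $k$ has source $V_Z$, which has odd dimension. This simple module belongs to a dihedral block $B_0$ of $C_G(z)/Z$. For $n\geq4$ it is $S_{B_0}$, because passing to the quotient by $Z$ halves the Cartan matrices. So $V_Z$ is trivial, by Theorem \ref{thm_good} if $n\geq4$ and by (B) if $n=3$. Every non-trivial subgroup of $P$ contains $Z$, so $V$ is endotrivial \cite{Th}. If $Z$ is central in $G$, then Corollary \ref{cor_central} allows us to take $V=k$.

A Morita equivalence between blocks over $k$ with endopermutation source lifts to $\OO$, with a source lifting the given one \cite[Theorem 1.13]{KL}. Trivial source bimodules lift to trivial source bimodules. As the standard blocks have different Cartan matrices, this proves parts 1 and 3 of Theorem \ref{thm_quat} and their dihedral counterparts. Part 2 is Proposition \ref{prop_realize}. Part 4 follows by composing the complex of Proposition \ref{prop_derived} with the Morita equivalences just found. By the Mackey formula, this preserves the conditions on vertices and sources.

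Finally, by (A) the source algebra of $k\otimes B$ is determined by a standard block and, in the quaternion case, by one of eight endotrivial modules. A source algebra over $\OO$ is determined by its reduction to $k$, since splendid Morita equivalences lift. This gives Corollary \ref{cor_puig}.
\end{proof}

\end{document}
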